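\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hG}{\widehat{\Gamma}}

\title[Simple lattices, torsion, and small covolume]{Simple lattices in a product of trees, torsion, and small covolume}
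\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{20E08, 20E32, 20F65, 22E40}

\begin{document}

\begin{abstract}
We construct simple cocompact lattices in products of two trees with any prescribed non-trivial finite group as vertex stabiliser. In a fixed product of trees, such lattices can have arbitrarily large finite subgroups and arbitrarily small covolume, while projecting densely to two fixed simple groups. This disproves a conjecture of Glasner and answers questions of Burger--Mozes and of Caprace--Le~Boudec.
\end{abstract}

\maketitle

\section{Introduction}

Wise \cite{Wis07} and Burger--Mozes \cite{BM00b} discovered that a uniform lattice in a product of two trees need not be residually finite, and Burger--Mozes showed that it can be simple. Selberg's lemma also fails in this setting. Hughes \cite[Theorem~A]{Hug22} built uniform lattices which are not virtually torsion-free, and so obtained the first hierarchically hyperbolic groups (HHGs, see \cite{BHS17}) with this property. By \cite{KW00}, the non-residually finite hyperbolic group recently announced in \cite{OAI26} yields hyperbolic examples too. None of these examples is simple; those of Hughes map onto a Burger--Mozes group, with all of the torsion in the kernel. In the other direction, the simple uniform lattices of \cite{BM00b,Rat07,Rad20,LLM23} are torsion-free. (For non-uniform simple lattices, see \cite{CR12}.)

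Torsion also governs how small the covolume of a lattice can be. Bass and Kulkarni \cite{BK90} showed that the Kazhdan--Margulis lower bound on covolumes fails for one tree. For two trees, Glasner conjectured that a positive lower bound holds for irreducible lattices with primitive local actions \cite[Conjecture~1.5]{Gla03} (see also \cite[\S1]{CV26}). Burger and Mozes asked for such a bound for uniform lattices with dense projections in a fixed product $G_1\times G_2$ of closed, non-discrete, locally quasi-primitive groups \cite[Question~1.2]{BM14}. Caprace and Le~Boudec proved that these lattices are uniformly discrete once the number of vertex orbits is bounded, and asked whether that hypothesis is needed \cite[Theorem~B and \S1.1]{CLB19}. Recently Caprace and Vast \cite{CV26} found irreducible lattices of arbitrarily small covolume when no condition is put on the local actions. Their lattices have infinite metabelian quotients, and they leave these three problems open.

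In this paper we construct uniform lattices which are simple and have prescribed torsion, and we use them to settle all three problems in the negative. Write $\calt_d$ for the $d$-regular tree and $G_d=U(\Alt(d))^+$ for the simple Burger--Mozes group with alternating local action. Haar measure on $G_{d_1}\times G_{d_2}$ is normalised so that vertex stabilisers have measure one.

\begin{thmx}[Theorem~\ref{thm.main}]\label{thmx.main}
Let $L$ be a non-trivial finite group and let $d_1,d_2\geq 9|L|+16$. For every $n\geq1$ and every odd $q>16n$ there is a uniform lattice $\Gamma<G_{d_1}\times G_{d_2}$ with dense projections such that
\begin{enumerate}
\item $\Gamma$ is simple;
\item the stabiliser in $\Gamma$ of every vertex of $\calt_{d_1}\times\calt_{d_2}$ is isomorphic to $L^n$;
\item $\Gamma$ has covolume $(q^2-1)/(2|L|^n)$.
\end{enumerate}
In particular, $\Gamma$ is a simple hierarchically hyperbolic group which is not virtually torsion-free.
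\end{thmx}

We know of no earlier simple uniform lattice in a product of trees which contains torsion. The degrees in Theorem~\ref{thmx.main} do not depend on $n$, and this gives the following.

\begin{corx}[Corollary~\ref{cor.covol}]
Let $d_1,d_2\geq34$. The covolumes of the simple uniform lattices with dense projections in $G_{d_1}\times G_{d_2}$ are dense in $(0,\infty)$. Moreover, for each identity neighbourhood $W$ there is such a lattice all of whose conjugates meet $W$ non-trivially.
\end{corx}

These lattices are irreducible and their local actions are $\Alt(d_1)$ and $\Alt(d_2)$, so they are counterexamples to Glasner's conjecture.

The construction starts from a square-tiled pillowcase in which the horizontal edges alone connect all the vertices, as do the vertical edges. We place $L^n$ at each vertex and, in the spirit of the towers in \cite{BK90}, let at most one coordinate act over each edge. This keeps the degrees bounded. The squares constrain the set of edges assigned to a coordinate, but a pillowcase of area $O(n^2)$ has room for $n$ disjoint admissible sets. We then attach loops which destroy the finite quotients and make the local actions alternating. The use of an embedded non-residually finite lattice for the first purpose comes from \cite{BM00b}. Its use to kill torsion in every finite quotient comes from \cite[\S4]{Hug22}, where the idea is credited to Cornulier.

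\section{Definitions}\label{sec.defns}

This section records the results we quote and introduces the finite objects which will encode our lattices.

The \emph{local action} of a group acting on a tree is the permutation group induced by a vertex stabiliser on the edges at that vertex. An automorphism is \emph{type-preserving} if it preserves each class of the bipartition. Number the edges of $\calt_d$ by $1,\dots,d$ so that each number appears once at each vertex. The group $U(\Alt(d))$ consists of the automorphisms which induce an even permutation of the numbers at every vertex, and $G_d$ is its type-preserving subgroup. For $d,d_1,d_2\geq6$ we have the following facts.
\begin{enumerate}[(Q1)]
\item\label{q.simple} $G_d$ is a closed, non-discrete, compactly generated, edge-transitive simple group \cite[\S3.2]{BM00a}.
\item\label{q.closure} A closed, non-discrete, vertex-transitive subgroup of $\Aut(\calt_d)$ with local action $\Alt(d)$ is conjugate to $U(\Alt(d))$ \cite[Propositions~3.2.2 and~3.3.1]{BM00a}.
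\item\label{q.nst} In a uniform lattice of $G_{d_1}\times G_{d_2}$ with dense projections, every non-trivial normal subgroup has finite index (\cite[Theorem~4.1]{BM00b}; see also \cite[Theorem~1.1]{BS06}).
\end{enumerate}
For a uniform lattice $\Gamma<G_{d_1}\times G_{d_2}$, Serre's formula reads $\covol(\Gamma)=\sum_z 1/|\Gamma_z|$, where $z$ runs over representatives of the $\Gamma$-orbits in any one of the four types of vertex of $\calt_{d_1}\times\calt_{d_2}$.

Let $A$ be a finite group and $V$ a non-empty finite set. A \emph{set of arrows} is a finite set $H$ equipped with:
\begin{itemize}
\item source and target maps $s,t\colon H\to V$;
\item commuting left and right actions of $A$ which preserve $s$ and $t$, the right action being free;
\item an involution $h\mapsto h^{-1}$, possibly with fixed points, such that $s(h^{-1})=t(h)$ and $(xhy)^{-1}=y^{-1}h^{-1}x^{-1}$ for $x,y\in A$.
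\end{itemize}
A \emph{direction} at $v\in V$ is an orbit $hA$ with $s(h)=v$.

Take two sets of arrows $H$ and $K$, called \emph{horizontal} and \emph{vertical}, and denote their sets of directions at $v$ by $D_1(v)$ and $D_2(v)$. A \emph{circuit} is a tuple $(h,k,h',k')\in H\times K\times H\times K$ in which, cyclically, each arrow ends where the next begins. Its \emph{shift} is $(h',k',h,k)$, its \emph{reflection} is $(h^{-1},k'^{-1},h'^{-1},k^{-1})$, and its \emph{gauge transforms} are the circuits
\[
(x_0^{-1}hx_1,\ x_1^{-1}kx_2,\ x_2^{-1}h'x_3,\ x_3^{-1}k'x_0),\qquad x_0,\dots,x_3\in A.
\]
A \emph{square datum} of degrees $(d_1,d_2)$ consists of $A,V,H,K$, with $|D_i(v)|=d_i$ for all $v$, and a set $R$ of circuits such that:
\begin{enumerate}[(S1)]
\item\label{s.sym} $R$ is closed under shift, reflection and gauge transforms;
\item\label{s.link} whenever $t(h)=s(k)$ there is a circuit $(h,k,h',k')\in R$, and the pair $(h',k')$ is unique up to replacement by $(h'x,x^{-1}k')$ with $x\in A$.
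\end{enumerate}
Given \ref{s.sym}, axiom \ref{s.link} is equivalent to its analogue at any other corner of a circuit, so the definition is symmetric in $H$ and $K$. It is a version, with vertex groups, of the VH-data of \cite[\S6]{BM00b} and \cite[\S3]{Rad20}.

Suppose that $s(h)=s(k)$. Applying \ref{s.link} to $(h^{-1},k)$ and reflecting, we find
\begin{equation}\label{eqn.corner}
(h,k',h'^{-1},k^{-1})\in R,
\end{equation}
with $(k',h')$ unique up to replacement by $(k'x,h'x)$. The \emph{transport} along $k$ is the map $\tr_k\colon D_1(s(k))\to D_1(t(k))$ given by $hA\mapsto h'A$. By \ref{s.sym} it is well defined and has inverse $\tr_{k^{-1}}$. For $x\in A$ put $\tr_x(hA)=x^{-1}hA$, so that $\tr_{kx}=\tr_x\circ\tr_k$.

A \emph{word} is a finite sequence of arrows and elements of $A$ in which each arrow begins where the previous arrow ends. It is \emph{vertical} if all of its arrows are vertical. Composing transports defines $\tr_w$ for a vertical word $w$. The maps $\tr_w$, for $w$ a closed vertical word at $v$, form the \emph{holonomy group} $\Hol_1(v)\leq\Sym(D_1(v))$. Transport along horizontal words and the group $\Hol_2(v)$ are defined symmetrically.

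\section{Square data and products}

We now pass from a square datum to a group acting on a product of trees. This is an instance of the developability of non-positively curved complexes of groups, but a direct argument is short and supplies notation needed later. Fix a square datum of degrees $d_1,d_2\geq3$. Assume that the horizontal arrows connect $V$ and that the vertical arrows do too.

Let $X=\calt_{d_1}\times\calt_{d_2}$. A \emph{frame} over a vertex $z\in X^0$ is a pair $(z,x)$ with $x\in A$. The group $A$ acts on the set $\calf$ of frames by $(z,x)\cdot y=(z,xy)$.

\begin{lemma}\label{lem.frames}
There is a map $\lambda\colon X^0\to V$, which we extend to frames by $\lambda(z,x)=\lambda(z)$, and there is a frame $\xi\cdot h$ for each frame $\xi$ and each arrow $h\in H\sqcup K$ with source $\lambda(\xi)$, such that the following hold.
\begin{enumerate}[(F1)]
\item\label{f.bij} If $\xi$ lies over $z$, then $h\mapsto\xi\cdot h$ is a bijection from the horizontal arrows with source $\lambda(z)$ to the frames over the horizontal neighbours of $z$, and $\lambda(\xi\cdot h)=t(h)$. The same holds vertically.
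\item\label{f.rel} We have $\xi\cdot(xhy)=\xi\cdot x\cdot h\cdot y$ and $\xi\cdot h\cdot h^{-1}=\xi$. If $(h,k,h',k')\in R$ begins at $\lambda(\xi)$, then $\xi\cdot h\cdot k\cdot h'\cdot k'=\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a labelling $\lambda$ of vertices by elements of $V$ and of oriented edges by arrows, compatible with sources, targets and inversion, such that:
\begin{enumerate}[(a)]
\item the labels of the edges leaving a vertex $z$ represent each horizontal and each vertical direction at $\lambda(z)$ exactly once;
\item the boundary of each square reads an element of $R$.
\end{enumerate}
Fix a vertex $o$. Label the horizontal and the vertical tree through $o$, working outwards from $o$, so that (a) holds within each of them. Every other vertex $z$ is the corner farthest from $o$ of exactly one square. By induction on $d(o,z)$, the two sides of this square which miss $z$ are already labelled, and \eqref{eqn.corner} provides labels for the two sides at $z$. Each edge is labelled once in this process, and (b) holds. The horizontal edges at the two ends of a vertical edge labelled $k$ have directions which correspond under the bijection $\tr_k$. Hence the horizontal half of (a) spreads from the horizontal tree through $o$ to all of $X$. The vertical half is symmetric.

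For $\xi=(z,x)$, condition (a) gives a unique edge $\varepsilon$, from $z$ to some $z'$, and a unique $x'\in A$ with $xh=\lambda(\varepsilon)x'$. Put $\xi\cdot h=(z',x')$. All assertions but the last are immediate. For the last, write $\xi\cdot h=(z_1,x_1)$ and $\xi\cdot h\cdot k=(z_2,x_2)$. Both the boundary of the square through $z,z_1,z_2$ and the circuit
\[
(xhx_1^{-1},\ x_1kx_2^{-1},\ x_2h',\ k'x^{-1})
\]
lie in $R$, and they have the same first two entries. By \ref{s.link} the other two sides of the square are labelled $x_2h'x_3^{-1}$ and $x_3k'x^{-1}$ for some $x_3\in A$. Thus $h'$ and $k'$ lead back to $(z,x)$.
\end{proof}

Let $\calf_v$ be the set of frames labelled $v$; it is non-empty as $V$ is connected. Let $\hG$ be the group of permutations of $\calf$ which preserve $\lambda$ and commute with $\xi\mapsto\xi\cdot w$ for every word $w$. By \ref{f.bij}, the group $\hG$ acts on $X$ through $\Aut(\calt_{d_1})\times\Aut(\calt_{d_2})$.

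\begin{prop}\label{prop.develop}
The group $\hG$ has the following properties.
\begin{enumerate}
\item It acts simply transitively on each $\calf_v$. Hence it has $|V|$ orbits of vertices in $X$, and each vertex stabiliser is isomorphic to $A$.
\item For $i=1,2$ it is vertex-transitive on $\calt_{d_i}$, with local action permutation isomorphic to $\Hol_i(v)$ for any $v\in V$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w$ be a closed word at $v$. By \ref{s.link} and \ref{f.rel}, we may absorb elements of $A$ into neighbouring arrows, replace a vertical arrow followed by a horizontal one with a pair in the other order, and replace consecutive arrows $h,h^{-1}x$ with $x$. None of these steps changes the effect of $w$ on any frame. They bring $w$ to the form $w_1w_2x$, where $x\in A$, the strings $w_1$ and $w_2$ consist of horizontal and vertical arrows respectively, and no arrow $h$ is followed by an arrow in $h^{-1}A$. Starting from any frame, $w_1$ and $w_2$ trace paths without backtracking in the two trees. So $\xi\cdot w=\xi$ if and only if $w_1$ and $w_2$ are empty and $x=1$. This condition does not depend on $\xi\in\calf_v$.

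Any two frames are joined by a word. Therefore, for $\xi,\xi'\in\calf_v$, the rule $\xi\cdot w\mapsto\xi'\cdot w$ defines an element of $\hG$, and it is the only one taking $\xi$ to $\xi'$. The stabiliser of a vertex $z$ acts simply transitively on $\{z\}\times A$ and commutes with right multiplication, so it is isomorphic to $A$. This proves (1).

For (2) take $i=1$. Since the vertical arrows connect $V$, every label occurs on every fibre $\{z_1\}\times\calt_{d_2}$, and vertex-transitivity follows from (1). A frame $\xi$ over this fibre gives a bijection $\phi_\xi$ from $D_1(\lambda(\xi))$ to the edges of $\calt_{d_1}$ at $z_1$, sending $hA$ to the projection of the edge from $\xi$ to $\xi\cdot h$. By \ref{f.rel} we have $\phi_{\xi\cdot w}\circ\tr_w=\phi_\xi$ for vertical words $w$. Fix $\xi\in\calf_v$ over the fibre. An element $\gamma\in\hG$ fixes $z_1$ exactly when $\gamma\xi=\xi\cdot w$ for a closed vertical word $w$ at $v$, and by (1) every such $w$ occurs. In this case $\gamma\circ\phi_\xi=\phi_{\gamma\xi}=\phi_\xi\circ\tr_w^{-1}$, which identifies the local action with $\Hol_1(v)$.
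\end{proof}

An \emph{involutive structure} on finite sets $(S,T)$ is a square datum with $V$ a point, $A$ trivial, $H=S$, $K=T$, and every arrow its own inverse. Thus it is a subset of $S\times T\times S\times T$, containing $(a',b',a,b)$ and $(a,b',a',b)$ along with $(a,b,a',b')$, in which each pair $(a,b)$ begins exactly one tuple. For this tuple $\tr_b(a)=a'$ and $\tr_a(b)=b'$. The next lemma is a variant of the construction in \cite[\S4]{LLM23}, arranged so that all transports are even.

\begin{lemma}\label{lem.loops}
If $|S|,|T|\geq18$, then there is an involutive structure on $(S,T)$ with the following properties.
\begin{enumerate}
\item The transports along $T$ generate $\Alt(S)$, and those along $S$ generate $\Alt(T)$.
\item Suppose that elements of order at most two in a finite group are assigned to $S\sqcup T$, so that $aba'b'=1$ for every tuple of the structure. Then the assignment is constant on $S$ and on $T$, and the two values commute.
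\end{enumerate}
\end{lemma}

\begin{proof}
Radu constructed a group acting simply transitively on the vertices of $\calt_6\times\calt_6$ with a simple subgroup of index four, necessarily the type-preserving subgroup \cite[Theorem~III(i) and \S3.1]{Rad20}. The quotient of $\calt_6\times\calt_6$ by this subgroup is a square complex $Y$ whose fundamental group is infinite and simple. Its $1$-skeleton is a $4$-cycle with each side replaced by six parallel edges. Let $S_0$ and $T_0$ be its sets of twelve horizontal and twelve vertical edges. Each pair in $S_0\times T_0$ lies on exactly one square, so the boundaries of the squares, read without orientations, form an involutive structure on $(S_0,T_0)$. Each transport exchanges two opposite families of six edges. It is therefore a product of six transpositions, and is even.

Regard $S_0,T_0$ as subsets of $S,T$. Choose disjoint triples $S_1,S_2\subset S\setminus S_0$ and $T_1,T_2\subset T\setminus T_0$. The five sets
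\begin{gather*}
S_0\times T_0,\qquad (S\setminus S_1)\times T_1,\qquad (S\setminus S_2)\times T_2,\\
S_1\times(T\setminus T_2),\qquad S_2\times(T\setminus T_1)
\end{gather*}
are pairwise disjoint. On the first use the structure above. Alternating groups of degree at least nine are generated by three involutions \cite{Nuz92}. So for $i=1,2$ we may choose involutions $\sigma_b$, $b\in T_i$, generating $\Alt(S\setminus S_i)$, and use the tuples $(a,b,\sigma_b(a),b)$ on $(S\setminus S_i)\times T_i$. Likewise, on the last two sets use tuples $(a,b,a,\sigma_a(b))$, where the $\sigma_a$ generate $\Alt(T\setminus T_2)$ and $\Alt(T\setminus T_1)$ respectively. For every remaining pair use $(a,b,a,b)$.

All transports are even, and $\tr_b=\sigma_b$ for $b\in T_1\cup T_2$. The groups $\Alt(S\setminus S_1)$ and $\Alt(S\setminus S_2)$ generate $\Alt(S)$. The same holds for $T$, giving (1).

An assignment as in (2) induces a homomorphism from $\pi_1(Y)$ to a finite group, which must be trivial. So two distinct edges in $S_0$ with the same endpoints receive the same value. For $b\in T_i$ and $a\in S\setminus S_i$ we have $\sigma_b(a)=bab$. Hence equality of values is an $\Alt(S\setminus S_i)$-invariant equivalence relation on $S\setminus S_i$ with a class of size at least two. By primitivity it has only one class. The two sets $S\setminus S_i$ overlap and cover $S$, so the assignment is constant on $S$. The same argument applies to $T$, and any one tuple shows that the values commute.
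\end{proof}

\section{Simple lattices with torsion}\label{sec.examples}

Fix $L,d_1,d_2,n,q$ as in Theorem~\ref{thmx.main}. We describe the pillowcase, build a square datum over it, and then study the resulting group.

Let $\Delta$ be the group of symmetries of the square grid $\ZZ^2$ generated by the translations
\[
\Lambda=\{(i,j)\in\ZZ^2 : i+qj\equiv0 \pmod{q^2-1}\}
\]
and the half-turn $\rho(i,j)=(1-i,-j)$. Then $\Delta=\Lambda\sqcup\Lambda\rho$, and $\Delta$ is generated by its half-turns. Since $q$ is odd, $i+j$ is even for $(i,j)\in\Lambda$. So each half-turn of $\Delta$ is centred at the midpoint of an edge, and $\Delta$ acts freely on vertices.

Let $P$ be the quotient of the grid by $\Delta$. Its vertex set $V$ has $(q^2-1)/2$ elements. Its oriented edges are the $\Delta$-orbits of oriented edges of the grid; two horizontal and two vertical ones leave each vertex. An oriented edge $e$ is \emph{folded} if it equals its reverse $\bar e$. A horizontal edge $e_1$ followed by a vertical edge $e_2$ extends uniquely to a \emph{boundary circuit} $(e_1,e_2,e_3,e_4)$, meaning the image of the boundary of a unit square.

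It is convenient to compute on the torus $\ZZ^2/\Lambda$, whose vertices we identify with $\ZZ/(q^2-1)$ by $(i,j)\mapsto i+qj$. Let $\mathsf e_m$ be the horizontal edge from $m$ to $m+1$, and $\mathsf f_m$ the vertical edge from $m$ to $m+q$. The square with lower left corner $m$ has horizontal sides $\mathsf e_m,\mathsf e_{m+q}$ and vertical sides $\mathsf f_m,\mathsf f_{m+1}$. Since $1$ and $q$ each generate $\ZZ/(q^2-1)$, we have the following.
\begin{enumerate}[(P1)]
\item\label{p.conn} The horizontal edges connect $V$, and any two of them are related by repeatedly passing to the opposite side of a square. The same holds for vertical edges.
\end{enumerate}
The map $\rho$ sends $\mathsf e_m$ to $\mathsf e_{-m}$ and $\mathsf f_m$ to $\mathsf f_{1-q-m}$, reversing orientations. So the folded edges are the two $\mathsf e_m$ with $2m=0$ and the two $\mathsf f_m$ with $2m=1-q$. The edge leaving $m$ to the east, west, north or south is folded exactly when $2m$ equals $0$, $2$, $1-q$ or $1+q$ respectively. These residues are distinct, which gives:
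\begin{enumerate}[(P1),start=2]
\item\label{p.fold} There are horizontal and vertical folded edges, and each vertex meets at most one folded edge.
\end{enumerate}

\begin{lemma}\label{lem.colour}
The unoriented edges of $P$ can be coloured by $0,1,\dots,n$ so that each of $1,\dots,n$ is used, folded edges have colour $0$, and each square is of one of two kinds:
\begin{itemize}
\item \emph{regular}: opposite sides have equal colours;
\item a \emph{junction}: three sides have the same non-zero colour and the fourth has colour $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a set of edges of the torus \emph{admissible} if, whenever it contains exactly one of two opposite sides of a square, it contains both of the other two sides. Unions and $\rho$-images of admissible sets are admissible. For $c\in\ZZ/(q^2-1)$ put
\[
C(c)=\{\mathsf f_{c+j},\ \mathsf e_{c+qj} : -q<j\leq q\}.
\]
We claim that $C(c)$ is admissible. The square at $m$ has exactly one vertical side in $C(c)$ only for $m=c\pm q$. Its horizontal sides are then of the form $\mathsf e_{c+qj}$ with $-1\leq j\leq2$. It has exactly one horizontal side in $C(c)$ only for $m=c\pm q^2=c\pm1$. Its vertical sides are then of the form $\mathsf f_{c+j}$ with $-1\leq j\leq 2$. This proves the claim.

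We have $\rho C(c)=C(-q-c)$. A given edge lies in $C(c)$ for $2q$ values of $c$. Also, $C(c)$ meets a given $C(c')$ only if $c-c'\in\{j,qj:|j|<2q\}$, hence for fewer than $8q$ values of $c$. Choose $c_1,\dots,c_n$ in turn so that $C(c_i)$ avoids the four folded edges and the sets $E_j=C(c_j)\cup\rho C(c_j)$ with $j<i$. This is possible, because the number of excluded values is at most
\[
8q+16q(n-1)<q^2-1.
\]
The sets $E_1,\dots,E_n$ are $\rho$-invariant, admissible and pairwise disjoint, and contain no folded edge. Give $E_i$ colour $i$ and all other edges colour $0$. This colouring descends to $P$.

Suppose that two opposite sides of a square have colours $i\neq j$, with $i\neq0$. The other two sides have colour $i$ by admissibility of $E_i$. If $j\neq0$ they would also have colour $j$. So $j=0$ and the square is a junction.
\end{proof}

We now define the arrows. Let $A=L^n$. For $1\leq i\leq n$ let $\pi_i\colon A\to L$ and $\iota_i\colon L\to A$ be the coordinate projection and inclusion, and let $\pi_0$ and $\iota_0$ be the trivial homomorphisms. Put $\Omega=L\times\{0,1,2,3\}$; we call the second coordinate the \emph{sheet}. Choose sets $B_1,B_2$ with $|B_i|=d_i-8|L|$, so that $|B_i|\geq|L|+16\geq18$. The \emph{basic} horizontal arrows are:
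\begin{itemize}
\item the pairs $(e,\omega)$, with $e$ a horizontal oriented edge of $P$ and $\omega\in\Omega$, having the endpoints of $e$ and inverse $(\bar e,\omega)$;
\item for each $v\in V$ and $a\in B_1$, an arrow $a_v$ from $v$ to $v$ which is its own inverse.
\end{itemize}
The basic vertical arrows are defined in the same way from the vertical edges and $B_2$. Let $A$ act on the basic arrows by fixing those which come from $B_1\sqcup B_2$, and by
\[
y*(e,(r,j))=(e,(\pi_i(y)r,j))\qquad\text{if $e$ has colour $i$.}
\]
This action commutes with inversion. It is faithful because each of the colours $1,\dots,n$ is used. An arrow is a symbol $\varepsilon x$ with $\varepsilon$ basic and $x\in A$, and we set
\[
y(\varepsilon x)y'=(y*\varepsilon)\,yxy',\qquad (\varepsilon x)^{-1}=(x^{-1}*\varepsilon^{-1})\,x^{-1}.
\]
This gives sets of arrows $H$ and $K$. The directions at $v$ correspond to the basic arrows leaving $v$, so $|D_i(v)|=2|\Omega|+|B_i|=d_i$.

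Let $R$ consist of all gauge transforms of the following three families of circuits.

\smallskip
\emph{Family I: squares of $P$.} Over each boundary circuit $(e_1,e_2,e_3,e_4)$ take the circuits of basic arrows $(e_p,(r_p,j_p))$, $p\in\ZZ/4$, such that $j_1=j_3$, $j_2=j_4$, and:
\begin{itemize}
\item $r_1=r_3$ and $r_2=r_4$, if the square is regular;
\item $r_{p-1}=r_{p+1}$ and $r_p=r_{p+1}^{-1}r_{p+2}$, if the square is a junction whose side of colour $0$ is $e_p$.
\end{itemize}

\smallskip
\emph{Family II: pairs of loops.} For $v\in V$, let $S_v$ consist of the arrows $a_v$, $a\in B_1$, together with the basic arrows over the folded horizontal edge at $v$, if there is one. Define $T_v$ likewise from vertical arrows. All of these arrows are their own inverses and are fixed by $*$, since folded edges have colour $0$. Take the tuples of an involutive structure on $(S_v,T_v)$ given by Lemma~\ref{lem.loops}.

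\smallskip
\emph{Family III: a loop and an unfolded edge.} Choose one orientation $e$ of each unfolded edge, and let $i$ be its colour. For $\ell\in L$, let $\theta_\ell$ be the involution of the arrows over $e$ which exchanges
\begin{align}
(e,(r,0))\,x&\ \longleftrightarrow\ (e,(r\ell,1))\,x,\label{eqn.shift}\\
(e,(r,2))\,x&\ \longleftrightarrow\ (e,(r,3))\,\iota_i(r\ell r^{-1})\,x,\label{eqn.twist}
\end{align}
for all $r\in L$ and $x\in A$. Let $\theta_*$ exchange $(e,(r,j))x$ and $(e,(r,j+2))x$ for $j=0,1$. These maps commute with both actions of $A$. For \eqref{eqn.twist} this follows from
\[
y\,\iota_i(r\ell r^{-1})=\iota_i\bigl(ur\ell(ur)^{-1}\bigr)\,y,\qquad u=\pi_i(y).
\]
Extend them to the arrows over $\bar e$ by $\theta(h^{-1})=\theta(h)^{-1}$. If $e$ is horizontal, choose a surjection $b\mapsto\theta_b$ from $B_2$ onto $\{\theta_\ell:\ell\in L\}\cup\{\theta_*,\mathrm{id}\}$, and take the circuits
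\[
(h,\ b_{t(h)},\ \theta_b(h)^{-1},\ b_{s(h)}),\qquad b\in B_2,\quad h\text{ over $e$ or $\bar e$}.
\]
If $e$ is vertical, use $B_1$ instead and take the circuits $(a_{s(k)},k,a_{t(k)},\theta_a(k)^{-1})$.

\begin{lemma}\label{lem.datum}
These sets form a square datum of degrees $(d_1,d_2)$.
\end{lemma}

\begin{proof}
Each family is closed under shift and reflection. For Family~I this is because the rules are symmetric, and for Family~III it is because each $\theta$ squares to the identity and commutes with inversion. Hence \ref{s.sym} holds.

Consider $h\in H$ and $k\in K$ with $t(h)=s(k)$. If both lie over edges of $P$, the pair is governed by Family~I. If one comes from $B_1\sqcup B_2$ and the other lies over an unfolded edge, it is governed by Family~III. Otherwise it is governed by Family~II. There is no overlap between Families I and II, by \ref{p.fold}. So we can check \ref{s.link} one family at a time.

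In Families I and II, each relevant pair of basic arrows begins exactly one listed circuit. Indeed, in Family~I any two consecutive $r_p$ can be chosen freely and determine the other two. Both families are invariant under the diagonal action $*$. At a junction this holds because $(ur_{p+1})^{-1}(ur_{p+2})=r_{p+1}^{-1}r_{p+2}$. A gauge transform reduces \ref{s.link} to the case where $h$ and $k$ are basic, and existence follows. If a gauge transform of a listed circuit has its first two entries basic, then $x_0=x_1=x_2$. Since $x_0^{-1}\varepsilon x_0=x_0^{-1}*\varepsilon$, it is obtained from a listed circuit by a replacement $(h',k')\mapsto(h'x,x^{-1}k')$. This gives uniqueness.

In Family~III, the maps $\theta_b$ and the arrows $b_v$ commute with $A$. So, for horizontal $e$, the gauge transforms of the listed circuits are exactly
\[
(h,\ b_{t(h)}y,\ y^{-1}\theta_b(h)^{-1}x,\ x^{-1}b_{s(h)}),\qquad x,y\in A,
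\]
with $b\in B_2$ and $h$ over $e$ or $\bar e$. Axiom \ref{s.link} can be read off from this. The vertical case is symmetric.
\end{proof}

By \ref{p.conn}, Proposition~\ref{prop.develop} applies. Let $\hG$ be the group it provides, and let $\Gamma$ be the subgroup which is type-preserving on both trees.

\begin{prop}\label{prop.lattice}
The group $\hG$ is a uniform lattice in $\Aut(\calt_{d_1})\times\Aut(\calt_{d_2})$. The subgroup $\Gamma$ has index four, has $|V|$ orbits of vertices of each type, and has vertex stabilisers isomorphic to $L^n$.
\end{prop}

\begin{proof}
The action on $X$ is proper and cocompact by Proposition~\ref{prop.develop}, so we must show that it is faithful. If $\gamma$ acts trivially on $X$, then $\gamma\xi=\xi\cdot c(\xi)$ for some function $c\colon\calf\to A$. Let $\varepsilon$ be a basic arrow leaving $\lambda(\xi)$. From $(\gamma\xi)\cdot\varepsilon=\gamma(\xi\cdot\varepsilon)$ and \ref{f.bij} we get $c(\xi)\,\varepsilon=\varepsilon\,c(\xi\cdot\varepsilon)$. That is,
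\[
c(\xi)*\varepsilon=\varepsilon\qquad\text{and}\qquad c(\xi\cdot\varepsilon)=c(\xi).
\]
As $V$ is connected, $c(\xi)$ fixes every basic arrow. So $c(\xi)=1$ and $\gamma=1$.

For $\xi\in\calf_v$ and $a\in B_1$, the element taking $\xi$ to $\xi\cdot a_v$ changes types in the first tree only. Similarly some element changes types in the second tree only. Hence $[\hG:\Gamma]=4$, and each $\hG$-orbit of vertices splits into four $\Gamma$-orbits, one of each type. Finally, the vertex stabilisers of $\hG$ preserve types and so lie in $\Gamma$.
\end{proof}

Next we determine the finite quotients.

\begin{prop}\label{prop.quotients}
Every finite quotient of $\hG$ has order at most four. Consequently $\Gamma$ has no proper subgroup of finite index.
\end{prop}

\begin{proof}
Let $N$ be a normal subgroup of finite index in $\hG$. The set $\Phi_v=N\backslash\calf_v$ has $[\hG:N]$ elements. A word from $u$ to $v$ induces a bijection $\Phi_u\to\Phi_v$, and the closed words at $v$ act transitively on $\Phi_v$. Write $w\equiv w'$ if two words induce the same bijection. It suffices to show that the closed words at $v$ induce at most four permutations.

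\emph{Step 1: the loops.} By Family~II and Lemma~\ref{lem.loops}(2), all of $S_v$ induces a single permutation $\alpha_v$, and all of $T_v$ a single permutation $\beta_v$. These commute and square to the identity. We omit the subscripts from now on.

\emph{Step 2: the group $A$ acts trivially.} For $h$ over an unfolded horizontal edge, Family~III gives $h\beta\equiv\beta\,\theta_b(h)$ for all $b\in B_2$. One of the $\theta_b$ is the identity, so $h\beta\equiv\beta h$, and then $\theta_b(h)\equiv h$ for all $b$. The symmetric statements hold for vertical edges and $\alpha$.

By \eqref{eqn.shift} and the definition of $\theta_*$, all basic arrows over an unfolded edge $e$ therefore induce the same bijection $[e]$. This is also true for folded edges, with $[e]=\alpha$ or $[e]=\beta$, by Step~1. Since $y\varepsilon=(y*\varepsilon)y$, we get $y[e]\equiv[e]y$ for all $y\in A$ and all $e$. For $1\leq i\leq n$, take an edge $e$ of colour $i$ with its chosen orientation. Then \eqref{eqn.twist} gives $[e]\equiv[e]\iota_i(\ell)$ for all $\ell\in L$. So $\iota_i(L)$ acts trivially on $\Phi_{t(e)}$, and hence on every $\Phi_v$ by connectedness. Thus $A$ acts trivially.

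\emph{Step 3: $\alpha$ and $\beta$ commute with every $[e]$.} By Steps 1 and 2, we have $\alpha[e]\equiv[e]\alpha$ when $e$ is vertical and when $e$ is a folded horizontal edge. Family~I gives $[e_1][e_2][e_3][e_4]\equiv1$ for each boundary circuit, so this relation passes from a horizontal edge to the opposite side of any square. By \ref{p.conn} and \ref{p.fold} it holds for all edges. The argument for $\beta$ is symmetric.

\emph{Step 4: the pillowcase.} Every closed word at $v$ now acts as an element of $\langle\alpha,\beta\rangle$ followed by the product $[p]$ of the $[e]$ along a closed edge path $p$ in $P$. Fix a lift $z\in\ZZ^2$ of $v$. Then $p$ lifts to a path from $z$ to $\delta z$ for a unique $\delta\in\Delta$. The tiled plane is simply connected, so $[p]$ depends only on $\delta$, and $\delta\mapsto[p]$ is a homomorphism. If $\delta$ is a half-turn, we may take $p=p_0\,e\,\bar p_0$ with $e$ folded. Then $[p]$ is $\alpha$ or $\beta$, by Step~3. Half-turns generate $\Delta$, so every closed word at $v$ acts as an element of $\langle\alpha,\beta\rangle$. Hence $[\hG:N]\leq4$.

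A subgroup of finite index in $\Gamma$ contains such an $N$, and so equals $\Gamma$.
\end{proof}

To apply the normal subgroup theorem we also need the local actions.

\begin{prop}\label{prop.local}
For $i=1,2$ the local action of $\hG$ on $\calt_{d_i}$ is $\Alt(d_i)$.
\end{prop}

\begin{proof}
The two cases are symmetric, so by Proposition~\ref{prop.develop}(2) it suffices to compute $\Hol_1(v)$ for one $v$. Ordering the two horizontal edges leaving each vertex identifies every $D_1(v)$ with $\Omega\sqcup\Omega\sqcup B_1$. We first check that all transports are even under these identifications. Note that a permutation of $\Omega$ of the form $\sigma\times\mathrm{id}$, with $\sigma\in\Sym(L)$, is even. So is the exchange of the two copies of $\Omega$.
\begin{itemize}
\item An element of $A$ fixes $B_1$ pointwise and acts on each copy of $\Omega$ by a map $\sigma\times\mathrm{id}$.
\item A basic arrow over a vertical edge of $P$ preserves or exchanges the copies of $\Omega$, acting on each by a map $\sigma\times\mathrm{id}$ (Family~I). If the edge is unfolded, it fixes $B_1$ pointwise (Family~III). If the edge is folded at $v$, then $S_v=B_1$ by \ref{p.fold}, and it permutes $B_1$ evenly (Family~II).
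\item An arrow $b_v$ with $b\in B_2$ permutes $S_v$ evenly (Family~II). On a copy of $\Omega$ over an unfolded edge it acts through $\theta_b$. This map is either the identity or an involution changing every sheet, in which case it is a product of $2|L|$ transpositions.
\end{itemize}
Thus $\Hol_1(v)\leq\Alt(D_1(v))$.

Now let $v$ be a vertex with a folded horizontal edge. By \ref{p.fold} we have $D_1(v)=S_v\sqcup\Omega'$, where $\Omega'$ is the copy of $\Omega$ over the other horizontal edge. The group $M$ generated by the transports along $T_v=B_2$ preserves this decomposition, and induces $\Alt(S_v)$ on $S_v$ by Lemma~\ref{lem.loops}(1). Since $|S_v|\geq|\Omega'|+18$, we have $|M|>|\Omega'|!$. So the kernel of the action of $M$ on $\Omega'$ is a non-trivial normal subgroup of $\Alt(S_v)$. Hence $\Hol_1(v)$ contains $\Alt(S_v)$, acting trivially on $\Omega'$.

By \ref{p.conn} and \ref{p.fold}, there is a word $w$, in basic arrows over vertical edges of $P$, from $v$ to a vertex with a folded vertical edge. Let $k$ be a basic arrow over that edge. A half-turn exchanges east and west, so $\tr_k$ exchanges the two copies of $\Omega$. The transport along $wkw^{-1}$ therefore preserves $B_1$ and exchanges the two copies of $\Omega$ at $v$. Conjugating by it, we find that $\Hol_1(v)$ also contains $\Alt(B_1\sqcup\Omega')$. The sets $S_v$ and $B_1\sqcup\Omega'$ cover $D_1(v)$ and meet in $B_1$, so their alternating groups generate $\Alt(D_1(v))$.
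\end{proof}

The three propositions combine to give the main result.

\begin{thm}[Theorem~\ref{thmx.main}]\label{thm.main}
Up to conjugacy, $\Gamma$ is a uniform lattice in $G_{d_1}\times G_{d_2}$ with dense projections. It is simple, its vertex stabilisers are isomorphic to $L^n$, and its covolume is $(q^2-1)/(2|L|^n)$. It is a hierarchically hyperbolic group and is not virtually torsion-free.
\end{thm}

\begin{proof}
If the image of $\hG$ in $\Aut(\calt_{d_i})$ were discrete, it would be an infinite, finitely generated, virtually free group. It would then have arbitrarily large finite quotients, contrary to Proposition~\ref{prop.quotients}. So its closure is non-discrete. The closure is vertex-transitive with local action $\Alt(d_i)$, by Propositions~\ref{prop.develop} and~\ref{prop.local}. By \ref{q.closure} we may conjugate so that it equals $U(\Alt(d_i))$ for $i=1,2$. The closure of the image of $\Gamma$ is then a subgroup of finite index in $G_{d_i}$, and equals $G_{d_i}$ by \ref{q.simple}.

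By \ref{q.nst}, a non-trivial normal subgroup of $\Gamma$ has finite index, so it equals $\Gamma$ by Proposition~\ref{prop.quotients}. The stabilisers are given by Proposition~\ref{prop.lattice}, and Serre's formula gives $\covol(\Gamma)=|V|/|L|^n$. The only subgroup of finite index in $\Gamma$ is $\Gamma$ itself, which has torsion. Finally, a uniform lattice in the product of the isometry groups of finitely many proper non-elementary hyperbolic spaces is an HHG \cite[Proposition~3.1]{Hug22}.
\end{proof}

\begin{corollary}\label{cor.covol}
Let $d_1,d_2\geq34$ and $G=G_{d_1}\times G_{d_2}$. The covolumes of the simple uniform lattices of $G$ with dense projections are dense in $(0,\infty)$. For each identity neighbourhood $W\subset G$, one of these lattices satisfies $g\Gamma g^{-1}\cap W\neq\{1\}$ for all $g\in G$.
\end{corollary}

\begin{proof}
Take $L=\ZZ/2$. Given $\tau>0$, let $q_n$ be the least odd integer greater than $\sqrt{2^{n+1}\tau}$. Then $q_n>16n$ for large $n$, and the covolumes $(q_n^2-1)/2^{n+1}$ converge to $\tau$.

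Fix a vertex $z$ of $X$. The neighbourhood $W$ contains a subgroup $W_0$ of finite index in the profinite group $G_z$. Every conjugate of $\Gamma$ meets $G_z$ in a group of order $2^n$, and hence meets $W_0$ non-trivially once $2^n>[G_z:W_0]$.
\end{proof}

\begin{remark}
Two natural strengthenings of Corollary~\ref{cor.covol} are impossible. A uniform lattice with dense projections in $G$ lies in only finitely many discrete subgroups \cite[Theorem~A]{CLB19}, so our lattices cannot be arranged in an infinite ascending chain like those of \cite{CV26}. Also, by \cite[Theorem~B]{CLB19}, the number of vertex orbits must tend to infinity as the covolume tends to zero. It can do so slowly: with $L=\ZZ/2$ and $q=16n+1$, covolume less than $\epsilon$ is reached with $O(\log^2(1/\epsilon))$ orbits of vertices.
\end{remark}

\end{document}
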